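\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin={3.5cm,3.5cm},hmargin={2cm,2cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{\textsc{Parking on the Poisson weighted infinite tree\\ and Aldous' minimal subtree problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider the complete graph on $n$ vertices with i.i.d.\ exponential edge lengths of mean $n$, and look for the largest subtree whose average edge length is at most $c$. Aldous showed in 1998 that its size becomes linear in $n$ at some critical value of $c$. He estimated this value to be $0.263$, and later predicted a scaling exponent $2$. We treat the question as a parking process on a supercritical tree whose edges have random capacities. We prove that the critical value is exactly $1/4$, and that there is an essential singularity instead of a power law: at $c=1/4+\eta$, the largest tree covers a fraction $\exp(-(\kappa+o(1))/\sqrt\eta)$ of the vertices, for a constant $\kappa\approx 0.81$ which we identify. We obtain the threshold and the constant $\kappa$ for every bounded law of car arrivals.
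\end{abstract}

\section{Introduction}
Parking goes back to Konheim \& Weiss \cite{KW}, who worked on a line, and Lackner \& Panholzer \cite{LP} carried the model over to \emph{rooted trees}. Its phase transition has been located on critical Bienaym\'e--Galton--Watson trees \cite{GP,CH,Con}, on the infinite binary tree \cite{ACCH}, and by Chen \& Contat \cite{CC} on supercritical geometric trees. The last paper ends by suggesting that a spot could hold several cars, and by pointing to the Derrida--Retaux model, whose transition has an essential singularity \cite{CDDHLS}.

With real-valued capacities, parking on a supercritical tree contains an older question. In the complete graph with exponential edge lengths of mean $n$, how large can a subtree be if its average edge length is at most $c$? Aldous \cite{A98} proved that the answer passes from $o(n)$ to order $n$ at a critical value, which is characterized through the recursive distributional equation
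\begin{equation}\label{eq:aldous}
Y\overset{(d)}{=}\sum_{i\geq1}(c-\ell_i+Y_i)_+ .
\end{equation}
Here $(\ell_i)$ is a Poisson process of rate $1$ on $(0,\infty)$, see also \cite[Section 7.2]{AB}. Numerical work gave the values $0.263$ and $0.265$, and the cavity method suggested that the density of the largest tree vanishes \emph{quadratically} at the threshold \cite{A98,A05}. In this paper, we determine the threshold and the near-critical behavior. Both differ from these predictions.

\paragraph{Parking with capacities.}
Let $\mu\neq\delta_0$ be a probability law on a bounded interval $[0,a]$, and let $c>0$. The \emph{Poisson weighted infinite tree} $\T$ has a root $\varnothing$, and each of its vertices has infinitely many children. The edges to these children carry \emph{capacities} $\xi_e$, which form a Poisson process of rate $c$ on $(0,\infty)$, independently for each vertex. Amounts of cars $(A_u:u\in\T)$, i.i.d.\ with law $\mu$, arrive on the vertices. They drive towards the root and fill the edges that they cross. The \emph{load} $X(u)$ is the amount of cars that visit $u$, so that
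$$X(u)=A_u+\sum_{v\text{ child of }u}\big(X(v)-\xi_{uv}\big)_+ .$$
It is defined as the increasing limit of the loads in $\T$ cut at height $r$, as $r\to\infty$. We write $X=X(\varnothing)$. If $\E[X]=\infty$, then infinitely many terms of the sum exceed $1$. Hence:
\begin{itemize}
\item either $\E[X]<\infty$ \emph{(subcritical regime)},
\item or $X=\infty$ almost surely \emph{(supercritical regime)}.
\end{itemize}
When $\mu=\delta_1$, the variable $c(X-1)$ is the smallest solution of \eqref{eq:aldous}.

\paragraph{Light trees.}
Give the edges of the complete graph $K_n$ i.i.d.\ exponential lengths $\ell_e$ of mean $n$, and give its vertices independent arrivals $A_v$ with law $\mu$. For a subtree $\bt$ of $K_n$, let $|\bt|$ be its number of vertices, $\ell(\bt)$ its total length and $A(\bt)$ its total amount of cars. The capacity of an edge is $\xi_e=\ell_e/c$. We say that $\bt$ is \emph{$c$-light} if $\ell(\bt)\leq cA(\bt)$, and we set
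$$N_n(c):=\max\{|\bt| : \bt\subset K_n\text{ is a $c$-light tree}\}.$$
Aldous' problem is the case $\mu=\delta_1$ (he divides by $|\bt|-1$ rather than $|\bt|$, which makes no difference here). ``With high probability'' always refers to $n\to\infty$. To state our results, we introduce
$$G(t):=\int \e^{ty}\mu(\dd y),\qquad \varphi(t):=t-t^2\,\frac{G'(t)}{G(t)},\qquad t_*:=\inf\{t>0:\varphi'(t)=0\}.$$
Since $\varphi'(0)=1$ and $\varphi(t)\to-\infty$ as $t\to\infty$, we have $0<t_*<\infty$.

\begin{theorem}[Location of the threshold]\label{thm:loc}
The parking process on $\T$ is subcritical if and only if
$$c\leq c_*:=\varphi(t_*).$$
Moreover, with high probability, $N_n(c)=O(\log n)$ if $c<c_*$, and $N_n(c)=O(\log^3n)$ if $c=c_*$, whereas $N_n(c)\geq\delta n$ for some $\delta=\delta(c)>0$ if $c>c_*$. For $\mu=\delta_1$, we have $c_*=1/4$.
\end{theorem}

The behavior just above $c_*$ involves a constant that does not depend on $\mu$. Define $\sigma_k(p,q)$ by $\sqrt{1+pt^2+qt^3}=\sum_{k\geq0}\sigma_k(p,q)t^k$, and put
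\begin{equation}\label{eq:Phi}
\Phi(p,q):=\sum_{k\geq0}\frac{\sigma_k(p,q)}{\Gamma(k-3/2)},\qquad f_{p,q}(y):=y^{-5/2}\,\Phi(py^2,qy^3).
\end{equation}
The function $\Phi$ is entire. We then set
$$\Lambda:=\sup\{p\geq0:\text{ there is }q\in\mathbb R\text{ such that }f_{p,q}\geq0\text{ on }(0,1]\}.$$
We will see that $0<\Lambda<\infty$ and that $\beta:=-\varphi''(t_*)$ is positive. Solving $\Phi=\partial_q\Phi=0$ numerically gives $\Lambda\approx7.83$, with $q\approx13$. No proof uses this approximation.

\begin{theorem}[Essential singularity]\label{thm:sing}
Let $\kappa:=t_*\sqrt{\beta\Lambda/6}$. For every $\gamma>0$ and every small enough $\eta>0$, with high probability,
$$\exp\Big(-\frac{\kappa+\gamma}{\sqrt\eta}\Big)\leq\frac{N_n(c_*+\eta)}{n}\leq\exp\Big(-\frac{\kappa-\gamma}{\sqrt\eta}\Big).$$
For $\mu=\delta_1$, we have $\kappa=\sqrt{\Lambda/12}$.
\end{theorem}

Let us compare these theorems with earlier work. The same question for \emph{paths} is well understood. Its threshold is $1/\e$ \cite{A98}, and its critical window was studied by Ding \cite{Ding} and by A\"id\'ekon \& Hu \cite{AH}, see also \cite{DSW} for cycles. Ding \& Goswami \cite{DG} proved that the density of the longest light path is $\exp(-\Theta(\eta^{-1/2}))$, which refuted the prediction made for paths in \cite{A05}. These works rest on the random walk formed by the lengths along a path, and on the fact that the threshold is given by a first moment. For trees the first moment only gives $c_*\geq\e^{-2}$, and we know of no rigorous progress on the threshold or on the singularity since \cite{A98}.

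To find the threshold, we follow \cite{ACCH,CC}: we decompose the configuration into \emph{fully parked trees} and enumerate them by the kernel method \cite{BMJ,Chen}. Theorem~\ref{thm:sing} needs more. We tow away the cars in excess of a level $L$ at every vertex, in the spirit of the cutoff of Brunet \& Derrida \cite{BD}. Towing remains as rare as $\e^{-t_*L}$ as long as $c-c_*$ is below $\beta\Lambda/(6L^2)$, and this gives the upper bound. The function $f_{p,q}$ appears as a deformation of the tail $y^{-5/2}$ of critical fully parked trees, which is known in the discrete setting \cite{Chen,CoCu}. For the lower bound, we show that near this value of $c$, the process with towing has a density about $\e^{-t_*L}$ of disjoint clusters that are large enough to pay for their own connection. The general plan of packing light pieces and then linking them is that of \cite{A98,DG}.

\paragraph{Examples.}
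Here are two special cases, to which we return in Section~\ref{sec:examples}.\medskip\\
\textit{Constant arrivals.} For $\mu=\delta_1$, Equation \eqref{eq:aldous} has a finite solution if and only if $c\leq1/4$. As $n\to\infty$ and then $\delta\to0$, the smallest average edge length of a tree with at least $\delta n$ vertices is
$$\frac14+\frac{\Lambda+o(1)}{12\log^2\delta}.$$
Furthermore, the minimal length $W_{n,k}$ of a tree with exactly $k$ vertices satisfies
\begin{equation}\label{eq:kmst}
W_{n,k}/k\longrightarrow 1/4\quad\text{in probability, whenever }\log n\ll k\ll n .
\end{equation}
This is the counterpart for small trees of Frieze's limit $W_{n,n}/n\to\zeta(3)$ \cite{Frieze}.\medskip\\
\textit{Bernoulli arrivals.} If $\mu=(1-\alpha)\delta_0+\alpha\delta_1$, a proportion $\alpha$ of the vertices are terminals. Then $c_*$ is the smallest cost per terminal of a macroscopic Steiner tree that may choose which terminals it serves.

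\paragraph{Outline of the paper.}
Section~\ref{sec:trans} introduces towing, relates $\T$ to $K_n$, and enumerates fully parked trees. In Section~\ref{sec:near} we analyze these trees near criticality when their loads are bounded. Section~\ref{sec:proba} contains the proofs of the two theorems.

\section{Phase transition}\label{sec:trans}
We will use the following standard facts.
\begin{itemize}
\item \emph{Pringsheim--Landau} \cite{FS,Widder}. A power series with nonnegative coefficients is singular at its radius of convergence, if finite. The Laplace transform of a positive measure is singular at its abscissa of convergence, if finite.
\item \emph{Mecke's formula} \cite{LaPe}. If $\Pi$ is a Poisson process with intensity $\lambda$ and $h\geq0$, then $\E\sum_{z\in\Pi}h(z,\Pi\setminus\{z\})=\int\E[h(z,\Pi)]\lambda(\dd z)$.
\item \emph{Mass transport} \cite{AS,AL}. If $h\geq0$ is an isomorphism-invariant function of a decorated tree and two vertices, then $\E\sum_u h(\T,\varnothing,u)=\E\sum_u h(\T,u,\varnothing)$.
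\item \emph{Local law of large numbers.} Keep only the edges of capacity less than $L<\infty$. The decorated balls of radius $r$ around two vertices of $K_n$ converge in total variation to two independent copies of the ball around $\varnothing$ in $\T$, see \cite{AS}. Hence $n^{-1}\sum_v h(K_n,v)\to\E[h(\T,\varnothing)]$ in probability, for any measurable function $h$ of this ball with $|h|\leq C(1+\deg v)$.
\end{itemize}

\subsection{Two regimes}
For $L\in(0,\infty]$, the loads of the \emph{parking process with towing at level $L$} are defined by
$$X^L(u)=A_u+\sum_{v\text{ child of }u}\big(X^L(v)\wedge L-\xi_{uv}\big)_+ .$$
The term indexed by $v$ is the \emph{flux} through the edge $uv$. On $\T$ we again take the increasing limit over finite heights, and we write $X^L=X^L(\varnothing)$. Its law increases with $L$ and with $c$. The positive fluxes entering the root form a Poisson process with intensity $c\,\P(X^L>y)\,\dd y$ on $(0,L)$.

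For a function $Q$ on $[0,\infty)$, let $\e^{*Q}$ be the measure $\delta_0+\sum_{k\geq1}Q^{*k}(y)\,\dd y/k!$. Our main object is the solution $Q=Q_{m,x}$ of
\begin{equation}\label{eq:volterra}
Q(y)=m-x\,(\mu*\e^{*Q})([0,y]),\qquad y\geq0,
\end{equation}
where $m,x\in\mathbb C$. If $b>2(|m|+\e|x|)$, the right-hand side is a contraction of the unit ball of $L^1(\e^{-by}\dd y)$. So \eqref{eq:volterra} has a unique locally bounded solution, and $Q_{m,x}(y)$ is entire in $(m,x)$, locally uniformly in $y$. By the same argument, a bounded solution on $[0,L]$ is the restriction of $Q_{m,x}$.

\begin{lemma}\label{lem:super}
Let $L\in(0,\infty]$ and $x>0$. Suppose that $Q=Q_{c,x}$ is nonnegative on $[0,L)$ and that $x\exp(\int_0^LQ)\leq c$. Let $Z$ be the sum of a variable with law $\mu$ and of the points of an independent Poisson process with intensity $Q$ on $(0,L)$. Then $X^L$ is stochastically smaller than $Z$, and
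$$x_\circ:=c\exp\big(-c\,\E[X^L\wedge L]\big)\geq x.$$
\end{lemma}
\begin{proof}
For $y<L$ we have $c\,\P(Z\leq y)=c\,\e^{-\int_0^LQ}(\mu*\e^{*Q})([0,y])\geq c-Q(y)$, that is $c\,\P(Z>y)\leq Q(y)$. Thus, if the loads of the children are dominated by $Z$, the intensity of the fluxes is at most $Q$, and the load of the parent is dominated by $Z$. Induction on the height gives the first claim. Then $c\,\E[X^L\wedge L]\leq\int_0^LQ$, which gives the second one.
\end{proof}

The link with light trees goes through the maximal \emph{surplus}
$$\Sigma_n(c):=\max_{\bt\subset K_n}\big(A(\bt)-\ell(\bt)/c\big).$$

\begin{lemma}\label{lem:compare}
Let $L<\infty$.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$, with high probability, $\Sigma_n(c)\leq n\big(\E[(X^L-L)_+]+\varepsilon\big)$.
\item[(ii)] For every $n$, we have $\P(\Sigma_n(c)>L)\leq n\,\P(X^L>L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
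Run the process on a finite rooted tree $\bt$, and call its loads $X^L_\bt$. Every car parks, is towed or leaves through the root, so
\begin{equation}\label{eq:conserv}
A(\bt)-\ell(\bt)/c\leq L+\sum_{v\in\bt}(X^L_\bt(v)-L)_+ .
\end{equation}

(i) Root $\bt$ anywhere and fix $r\geq1$. By deleting the edges whose height lies in a suitable class modulo $r$, we cut $\bt$ into at most $1+n/r$ trees of height less than $r$. Applying \eqref{eq:conserv} to each of them gives $\Sigma_n(c)\leq L(1+n/r)+\sum_vh(K_n,v)$, where $h(K_n,v)$ is the maximum of $(X^L_{\mathbf s}(v)-L)_+$ over the trees $\mathbf s$ rooted at $v$ of height at most $r$. Edges of capacity at least $L$ carry no flux, so the local law of large numbers applies. Since $h(\T,\varnothing)\leq(X^L-L)_+$, it remains to take $r$ large.

(ii) By \eqref{eq:conserv}, it suffices to show that for a fixed vertex $v$, the event
$$E=\{X_\bt^L(v)>L\text{ for some tree $\bt$ rooted at }v\}$$
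has probability at most $\P(X^L>L)$. We use a replacement argument in the manner of McDiarmid \cite{McD}. Let $\mathcal S$ be the tree of self-avoiding paths starting from $v$. Each $\bt$ lifts to a subtree of $\mathcal S$ which contains at most one copy of each edge and of each vertex of $K_n$. Initially, all the copies of an edge or vertex share the same variable $Y$. We give them independent variables $Y_i$ instead, treating the edges and vertices of $K_n$ one at a time.

Given all the other variables, the event that some lift has a root load above $L$ is of the form $\bigcup_i\{Y_i\in I_i\}$. The sets $I_i$ are nested, because loads are monotone in each variable. The probability of this event is therefore $\max_i\P(Y\in I_i)$ before the replacement, and at least as large afterwards.

At the end, $\mathcal S$ has independent decorations. It then embeds in $\T$: color the children of each vertex of $\T$ uniformly with $n$ colors, and keep the first child of each color that is needed. The claim follows by monotonicity.
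\end{proof}

\subsection{Fully parked trees}
A finite rooted tree with arrivals and capacities is \emph{fully parked} if all its edges carry a positive flux. We define a measure $w$ on decorated rooted trees as follows. Each rooted tree on $\{1,\dots,k\}$ has weight $1/k!$, its arrivals have law $\mu^{\otimes k}$, and its capacities follow the Lebesgue measure on $(0,\infty)^{k-1}$. We then forget the labels.

Restrict $x^{|\bt|}w(\dd\bt)$ to the fully parked trees whose loads are all at most $L$, and let $F_L(x;\dd y)$ be the image of this measure by the load of the root. We write
$$\overline F_L(x;y):=F_L(x;(y,\infty))\qquad\text{and}\qquad M_L(x):=F_L(x;[0,\infty))=\sum_{k\geq1}M_{L,k}\,x^k,$$
and we drop the index when $L=\infty$. A subtree with root load $y$ sends a flux which is distributed according to the Lebesgue measure on $(0,y)$. Splitting at the root therefore gives the Tutte equation
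\begin{equation}\label{eq:tutte}
F_L(x;\cdot)=x\,\mu*\e^{*\overline F_L(x;\cdot)}\quad\text{on }[0,L].
\end{equation}
Comparing with \eqref{eq:volterra}, we see that
\begin{equation}\label{eq:FQ}
\text{if }m=M_L(x)<\infty,\quad\text{then}\quad\overline F_L(x;\cdot)=Q_{m,x}\text{ on }[0,L].
\end{equation}

We first solve the case $L=\infty$. Let $\widehat F(x,s):=\int\e^{sy}F(x;\dd y)$, and set
$$\hat x(t):=\frac{t}{G(t)}\exp\Big(-\frac{tG'(t)}{G(t)}\Big),\qquad x_*:=\hat x(t_*),\qquad \widehat F_*(s):=\widehat F(x_*,s).$$
We will also need the function
$$H_{m,x}(s):=\frac ms+\log s-\log G(s)-\log x,\qquad H_*:=H_{c_*,x_*},$$
and the analytic function $\Theta(\zeta)=1+\zeta+O(\zeta^2)$ defined near $0$ by $\Theta-\log\Theta=1+\zeta^2/2$.

\begin{proposition}\label{prop:kernel}
We have $M(\hat x(t))=\varphi(t)$ for $0\leq t\leq t_*$. Moreover $\widehat F_*(t_*)=t_*$, and $\widehat F_*$ has no other fixed point in the half-plane $\{\Re s\leq t_*\}$. Finally $\beta>0$, and for $s<t_*$ close to $t_*$,
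\begin{equation}\label{eq:Tstar}
\widehat F_*(s)/s=\Theta\big(\sqrt{2(H_*(s)-1)}\big),\qquad H_*(s)-1=\frac{\beta}{6t_*^2}(t_*-s)^3+O(|t_*-s|^4).
\end{equation}
\end{proposition}
\begin{proof}
The function $\widehat F$ is a formal power series in $(x,s)$ with finite nonnegative coefficients, and \eqref{eq:tutte} reads
\begin{equation}\label{eq:catalytic}
\widehat F=xG(s)\exp\Big(\frac{\widehat F-M(x)}{s}\Big).
\end{equation}
Differentiating gives $s^2\partial_s\widehat F=\widehat F\cdot(s^2G'/G+s\,\partial_s\widehat F-\widehat F+M)$. Let $S(x)=x+\cdots$ be the unique formal series such that $S=\widehat F(x,S)$. Its coefficients are nonnegative. When we substitute $s=S$, the derivative $\partial_s\widehat F$ cancels and we get $M=\varphi(S)$. Then \eqref{eq:catalytic} gives $x=\hat x(S)$.

Now $\hat x'(t)/\hat x(t)=\varphi'(t)/t$, so $\hat x$ is a bijection from $[0,t_*)$ to $[0,x_*)$ with an analytic inverse. By Pringsheim's theorem, $S$ converges to this inverse on $[0,x_*)$, and $M=\varphi(S)$ there. Monotone convergence extends this to $x_*$, with $S(x_*)=t_*$. The identities $S=\widehat F(x,S)$ and $S'=\partial_x\widehat F+S'\partial_s\widehat F$ only involve nonnegative terms, so they hold numerically for $x<x_*$. Letting $x\uparrow x_*$, we obtain $\widehat F_*(t_*)=t_*$ and $\widehat F_*'(t_*)\leq1$.

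If $\Re s<t_*$, then $|\widehat F_*'(s)|\leq\widehat F_*'(\Re s)<1$, and so $|\widehat F_*(s)-t_*|<|s-t_*|$. If $\Re s=t_*$ and $s\neq t_*$, then $|\widehat F_*(s)|\leq t_*<|s|$. Hence the fixed point is unique.

Let $T(s)=\widehat F_*(s)/s$ for $s>0$. By \eqref{eq:catalytic} we have $T-\log T=H_*$. On $(0,t_*]$ we also have $\widehat F_*(s)-s\geq\frac12\widehat F_*''(0)(t_*-s)^2$. This proves the first formula in \eqref{eq:Tstar}, and shows that $H_*-1$ vanishes at $t_*$ to order at most $4$. The second formula follows from $H_*'(s)=(\varphi(s)-c_*)/s^2$. Clearly $\beta\geq0$.

Suppose that $\beta=0$. The order is then exactly $4$, so $T$ extends analytically through $t_*$, where it has a strict local minimum equal to $1$. By Landau's theorem, the abscissa of convergence $s_1$ of $\widehat F_*$ is larger than $t_*$. The function $T(s)=\int F(x_*;\dd y)\int_{-\infty}^y\e^{sr}\dd r$ is convex, hence increasing on $(t_*,s_1)$. Since $T-\log T=H_*$ there and $H_*(s)\to-\infty$ as $s\to\infty$, we have $s_1<\infty$ and $1<T(s_1-)<\infty$. Inverting $T\mapsto T-\log T$ then extends $T$ through $s_1$, which contradicts Landau's theorem.
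\end{proof}

We write $Q_*:=Q_{c_*,x_*}=\overline F(x_*;\cdot)$. Taking total masses in \eqref{eq:tutte} gives $c_*=x_*\exp(\int_0^\infty Q_*)$. Thus Lemma~\ref{lem:super} applies to $(c_*,x_*)$ for every $L$, and for $L=\infty$ the law of $Z$ is $F(x_*;\cdot)/c_*$. In particular,
\begin{equation}\label{eq:subcrit}
\E[\e^{t_*X}]\leq t_*/c_*\qquad\text{for all }c\leq c_*.
\end{equation}

\subsection{Decomposition into fully-parked components}
In this section, $c>0$ and $L<\infty$ are fixed. For $u\in\T$, run the process with towing, all the cars driving towards $u$. The \emph{cluster} $\Cl(u)$ is the connected component of $u$ formed by the edges with positive flux. No car enters a cluster from outside. So a finite cluster has the same loads as if it were alone, and its total capacity is at most its total amount of cars. A \emph{branch} is a pair $(\xi,\mathcal B)$ made of the capacity of an edge and of the decorated tree beyond this edge.

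\begin{lemma}\label{lem:boltzmann}
On the event that it is finite and that its loads are at most $L$, the cluster $\Cl(\varnothing)$ has law $c^{-1}x_\circ^{|\bt|}w(\dd\bt)$, restricted to the fully parked trees with loads at most $L$. Given such a value $\bt$, the branches hanging from the vertices of $\bt$ form independent Poisson processes with intensity at most $c\,\dd\xi\,\P(\T\in\dd\mathcal B)$.
\end{lemma}
\begin{proof}
By iterating Mecke's formula, the subtrees of $\T$ containing $\varnothing$ have intensity $c^{|\bt|-1}w(\dd\bt)$. Seen from such a subtree, the other branches at its vertices form independent Poisson processes with intensity $c\,\dd\xi\,\P(\T\in\dd\mathcal B)$. A fully parked subtree with loads at most $L$ is equal to $\Cl(\varnothing)$ if and only if none of these branches sends a positive flux. At each vertex this has probability $\exp(-c\,\E[X^L\wedge L])=x_\circ/c$, and conditioning on it restricts the intensity.
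\end{proof}

Fix $V\geq1$ and put $V'=10^4V$. We say that $u$ is \emph{good} if $V\leq|\Cl(u)|\leq V'$ and all the loads of $\Cl(u)$ are at most $L$. Good clusters overlap a lot, since a vertex with a high load belongs to the clusters of many other vertices. The next lemma controls this effect. Let $D$ be the number of good vertices $u$ such that $\Cl(u)$ and $\Cl(\varnothing)$ share a vertex.

\begin{lemma}\label{lem:overlap}
We have $\E[D\mid\varnothing\text{ is good}]\leq3V'^2/\P(X^L\geq L)$.
\end{lemma}
\begin{proof}
Let $u\neq v$, and let $\mathcal B$ be the component of $u$ in $\T\setminus\{v\}$. We say that $v$ \emph{feeds} $u$ if $v\in\Cl(u)$ and if $\Cl(u)\cap\mathcal B$ has at most $V'$ vertices, all with loads at most $L$. When the cars drive towards $u$, the flux entering $\mathcal B$ is $y=(Y\wedge L-\xi)_+$. Here $\xi$ is the capacity of the edge from $v$ to $\mathcal B$, and $Y$ is the load of $v$ in the tree $\T\setminus\mathcal B$ rooted at $v$. This flux is the same for all $u\in\mathcal B$. So the number of vertices of $\mathcal B$ fed by $v$ is a function $\nu(\mathcal B,y)$, which vanishes unless $0<y\leq L$. Set
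$$I:=c\int_0^L\E[\nu(\T,y)]\,\dd y .$$
By Mecke's formula, the mean number of vertices fed by $\varnothing$ is
$$c\int_0^L\P(X^L>y)\,\E[\nu(\T,y)]\,\dd y\geq\P(X^L\geq L)\,I.$$
On the other hand, at most $2V'$ vertices feed $\varnothing$. Indeed, if two of them are not on a common ancestral line, then $|\Cl(\varnothing)|\leq2V'$. Otherwise they all lie on one line, at heights at most $V'$. Mass transport thus gives $I\leq2V'/\P(X^L\geq L)$.

Now condition on a good value $\bt$ of $\Cl(\varnothing)$. A good vertex $u\notin\bt$ whose cluster meets $\bt$ lies in a branch hanging from some $v\in\bt$, and is fed by $v$. The load $Y$ does not depend on this branch. By Lemma~\ref{lem:boltzmann} and Mecke's formula, each $v\in\bt$ therefore accounts for at most $I$ such vertices on average. The conditional mean of $D$ is at most $V'+V'I$, which proves the lemma.
\end{proof}

\begin{proposition}[Packing]\label{prop:packing}
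If $\rho<\P(\varnothing\text{ is good})\,\P(X^L\geq L)/(3V'^2)$, then with high probability $K_n$ contains at least $\rho n$ vertex-disjoint $c$-light trees, each with at least $V$ vertices.
\end{proposition}
\begin{proof}
Keep only the edges of capacity less than $L$. If the ball of radius $r$ around $u$ is a tree, let $\Cl_r(u)$ be the cluster of $u$ computed in this ball. Define \emph{$r$-good} vertices and the numbers $D_r(u)$ as above, using $\Cl_r$ instead of $\Cl$.

In $\T$, the cluster $\Cl_r(u)$ increases to $\Cl(u)$. For large $r$ it is thus equal to $\Cl(u)$ if the latter is finite, and too large to be good otherwise. Only the finitely many vertices within distance $2V'$ of $\varnothing$ matter for $D_r(\varnothing)$ when $\varnothing$ is $r$-good. By dominated convergence, Jensen's inequality and Lemma~\ref{lem:overlap},
$$\lim_{r\to\infty}\E\Big[\frac{\mathbf 1_{\varnothing\text{ is $r$-good}}}{D_r(\varnothing)}\Big]=\E\Big[\frac{\mathbf 1_{\varnothing\text{ is good}}}{D}\Big]>\rho .$$
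Fix a large $r$. By the local law of large numbers, $\sum_{u\ r\text{-good}}1/D_r(u)\geq\rho n$ in $K_n$ with high probability. We conclude with the Caro--Wei argument. Order the $r$-good vertices at random, and keep $u$ if it comes first among those whose cluster meets $\Cl_r(u)$. The clusters that are kept are disjoint and $c$-light, and their mean number is the sum above.
\end{proof}

\section{Fully parked trees near criticality}\label{sec:near}
\subsection{Scaling limit}
We say that $(m,x)$ has \emph{coordinates $(p,q)$ at scale $L$} if
\begin{equation}\label{eq:coord}
m=c_*+\frac{\beta}{6L^2}\Big(p+\frac{q}{t_*L}\Big),\qquad x=x_*\exp\Big(\frac{\beta p}{6t_*L^2}\Big).
\end{equation}
With $C_0:=\sqrt{\beta/3}/t_*$, we then define the entire function
$$\Phi_L(p,q):=C_0^{-1}L^{5/2}\e^{t_*L}Q_{m,x}(L).$$
The same pair $(m,x)$ has coordinates $(py^2,qy^3)$ at scale $Ly$, so that
\begin{equation}\label{eq:rescale}
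Q_{m,x}(Ly)=C_0\,(Ly)^{-5/2}\e^{-t_*Ly}\,\Phi_{Ly}(py^2,qy^3),\qquad y>0.
\end{equation}

\begin{proposition}\label{prop:scaling}
As $L\to\infty$, we have $\Phi_L\to\Phi$ locally uniformly on $\mathbb C^2$, and hence with all derivatives. Moreover, for $(p,q)$ in a bounded set and $L$ large,
\begin{equation}\label{eq:tail}
|Q_{m,x}(L+y)|\leq CL^{-5/2}\e^{-t_*L}\e^{-t_*y/2}\quad(y\geq0),\qquad\text{and}\qquad m=x\exp\Big(\int_0^\infty Q_{m,x}\Big).
\end{equation}
\end{proposition}
\begin{proof}
All estimates are uniform for $(p,q)$ in a bounded set. Write $Q=Q_{m,x}$ and $\widehat Q(s)=\int_0^\infty\e^{sy}Q(y)\dd y$. For a large constant $b$ and $\Re s\leq-b$, we have $|\widehat Q(s)|\leq1$, and by \eqref{eq:volterra} the number $h=\widehat Q(s)$ solves
\begin{equation}\label{eq:root}
m+sh-xG(s)\e^h=0 .
\end{equation}
For $(m,x)=(c_*,x_*)$, the root $\widehat Q_*(s)=(\widehat F_*(s)-c_*)/s$ is continuous on $\mathbb H=\{\Re s\leq t_*\}$. The derivative of \eqref{eq:root} in $h$ at this root is $s-\widehat F_*(s)$. By Proposition~\ref{prop:kernel}, the root is simple except at $s=t_*$.

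\medskip\noindent\textit{Analytic continuation.} We construct an analytic root of \eqref{eq:root} in three regions.

(a) Near $t_*$, put $s=t_*-z/L$. We have $H_{m,x}(s)=H_*(s)+(m-c_*)/s-\log(x/x_*)$. For $1\leq|z|\leq rL$ with $r$ small, \eqref{eq:Tstar} and \eqref{eq:coord} give
$$2(H_{m,x}(s)-1)=C_0^2L^{-3}\big(P(z)+O(|z|^4/L)\big),\qquad\text{where}\quad P(z):=z^3+pz+q .$$
Choose $R$ large and $r$ small, so that both $P(z)$ and the bracket on the right differ from $z^3$ by at most $|z|^3/2$ when $R\leq|z|\leq rL$. On the part of this annulus where $|\arg z|<3\pi/4$, we take the square root close to $z^{3/2}$ and define
$$T(s):=\Theta\big(\sqrt{2(H_{m,x}(s)-1)}\big).$$
Then $h=T(s)-m/s$ solves \eqref{eq:root}. Furthermore,
\begin{equation}\label{eq:local}
|T(s)-1|\leq C|s-t_*|^{3/2},\qquad L^{3/2}\big(T(t_*-z/L)-1\big)\to C_0\sqrt{P(z)}\quad\text{locally uniformly in }z.
\end{equation}

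(b) On the compact set $\{s\in\mathbb H:|s|\leq2b,\ |s-t_*|\geq r/2\}$, the implicit function theorem gives, for large $L$, a unique root close to $\widehat Q_*(s)$. It is analytic and bounded on a neighborhood of this set which does not depend on $L$.

(c) On $\{\Re s\leq t_*+1,\ |s|\geq b\}$, the function $G$ is bounded. If $b$ is large enough, $h\mapsto(xG(s)\e^h-m)/s$ is a contraction of the closed unit disk. Its fixed point is analytic in $s$, equals $(xG(s)-m)/s+O(|s|^{-2})$, and coincides with $\widehat Q(s)$ when $\Re s\leq-b$.

Where two of these regions overlap in $\mathbb H$, both roots converge uniformly to the simple root $\widehat Q_*$ as $L\to\infty$. For (a), this follows from \eqref{eq:Tstar} by analytic continuation from the real axis. The roots therefore agree for large $L$, and they continue $\widehat Q$ analytically to $\{\Re s<t_*-R/L\}$.

\medskip\noindent\textit{Inversion.} By \eqref{eq:volterra}, the function $Q(y)-x\mu((y,\infty))$ is continuous on $[0,\infty)$. It equals $Q(y)$ for $y\geq a$, and its transform is $J(s)=\widehat Q(s)-x(G(s)-1)/s$. In region (c) we have $J(s)=(x-m)/s+O(|s|^{-2})$, so $J'''(s)=O(|s|^{-2})$ at infinity in $\mathbb H$ by Cauchy's estimates. We may thus apply Fourier inversion to $J'''$ on the line $\Re s=-b-1$ and move the contour. This gives
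$$y^3Q(y)=\frac1{2\pi i}\int_{\Re s=t_*-2R/L}\e^{-sy}J'''(s)\,\dd s,\qquad y\geq a .$$
On this line, $|J'''(s)|\leq C|s-t_*|^{-3/2}$. For $|s-t_*|\leq r/2$ this follows from \eqref{eq:local} and Cauchy's estimate on a disk of radius $|s-t_*|/4$, and elsewhere from (b) and (c). Hence $|Q(y)|\leq Cy^{-3}L^{1/2}\e^{-(t_*-2R/L)y}$, which implies the bound in \eqref{eq:tail}. In particular, the integral defining $\widehat Q$ converges for $\Re s<t_*/2$, and \eqref{eq:root} at $s=0$ is the identity in \eqref{eq:tail}.

Finally, take $y=L$ and $s=t_*-z/L$. By \eqref{eq:local} and dominated convergence,
$$\Phi_L(p,q)\longrightarrow-\frac1{2\pi i}\int_{\Re z=2R}\e^{z}\,(\sqrt P)'''(z)\,\dd z .$$
We expand $\sqrt{P(z)}=\sum_k\sigma_k(p,q)z^{3/2-k}$ and integrate term by term, using $\frac1{2\pi i}\int\e^zz^{-\alpha}\dd z=1/\Gamma(\alpha)$ for $\alpha>1$. The result is $\Phi(p,q)$.
\end{proof}

\subsection{The scaling function}
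\begin{lemma}\label{lem:f}
Let $p\geq0$, $q\in\mathbb R$ and $f=f_{p,q}$.
\begin{enumerate}
\item[(i)] If $(p,q)\neq(0,0)$, then $f$ takes a negative value on $(0,\infty)$.
\item[(ii)] If $f\geq0$ on $(0,y_0]$ and $f(y_0)=0$, then $f'(y_0)<0$.
\item[(iii)] If $\partial_qf\geq0$ on $(0,1)$, then $\partial_q^2\Phi(p,q)<0$.
\end{enumerate}
Consequently $0<\Lambda<\infty$, and for every $p\in(0,\Lambda)$ there is $q$ such that $f_{p,q}>0$ on $(0,1]$.
\end{lemma}
\begin{proof}
We have $f(y)=\sum_k\sigma_ky^{k-5/2}/\Gamma(k-3/2)$, and the $\sigma_k$ grow at most exponentially. Laplace transforms can thus be computed term by term for large $z$.

(i) We find $\int_0^\infty\e^{-zy}y^2f(y)\dd y=(\sqrt P)''(z)$. The polynomial $P$ has a single real root $z_0$, and this root is simple. If $f\geq0$, Landau's theorem extends the identity to all $z>z_0$. This is absurd, since $(\sqrt P)''(z)\to-\infty$ as $z\downarrow z_0$.

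(ii) View each $y_+^{k-5/2}/\Gamma(k-3/2)$ as the usual distribution with Laplace transform $z^{3/2-k}$, see \cite{GS}. Their sum with coefficients $\sigma_k$ is a distribution $\mathsf f$ on $[0,\infty)$ with transform $\sqrt P$. It acts by ordinary integration against $f$ on the test functions that vanish to second order at $0$. The transform of $\mathsf f*\mathsf f$ is the polynomial $P$, so $\mathsf f*\mathsf f$ vanishes on $(0,\infty)$. On the other hand, $(\mathsf f*\mathsf f)(y_0)=2\langle\mathsf f,\chi f(y_0-\cdot)\rangle$, where $\chi$ is smooth, equals $1$ on $(-\infty,y_0/3]$, and satisfies $\chi(y)+\chi(y_0-y)=1$. If $f(y_0)=f'(y_0)=0$, this is the convergent integral $\int_0^{y_0}f(y)f(y_0-y)\dd y$. It is positive because $f$ is nonnegative, analytic and not identically zero, a contradiction.

(iii) The function $g=\partial_qf$ is locally integrable, with transform $\frac12P^{-1/2}$. The transform of $\partial_q^2f$ is $-\frac14P^{-3/2}$. Hence $\partial_q^2\Phi(p,q)=-2\,(g*g*g)(1)<0$.

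For the last claim, note that $\Phi(0,0)=1/\Gamma(-3/2)>0$, so $\Lambda>0$. By (i) and compactness, there are $y_1,\dots,y_j>0$ and $\varepsilon>0$ such that
\begin{equation}\label{eq:arc}
\min_if_{p,q}(y_i)\leq-\varepsilon\qquad\text{whenever }p\geq0\text{ and }p^3+q^2=1 .
\end{equation}
By scaling, the closed set of pairs $(p,q)$ with $p\geq0$ and $f_{p,q}\geq0$ on $(0,1]$ is therefore bounded. So $\Lambda$ is finite and is attained at some $(\Lambda,q_0)$. By (ii), $f_{\Lambda,q_0}$ has no zero in $(0,1)$. The pairs $(\Lambda y^2,q_0y^3)$ with $0<y<1$ have the required property.
\end{proof}

\subsection{Bounded loads}
We first show that towing stays rare as long as $p<\Lambda$.

\begin{proposition}\label{prop:meta}
Let $p\in(0,\Lambda)$, let $q$ be given by Lemma~\ref{lem:f}, and let $(c,x)$ have coordinates $(p,q)$ at scale $L$. Then, for large $L$,
$$\E[\e^{t_*X^L}]\leq C,\qquad x_\circ\geq x,\qquad\text{and}\qquad\P(X^L\geq L)\geq\e^{-(t_*+o(1))L}.$$
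\end{proposition}
\begin{proof}
Let $Q=Q_{c,x}$. The function $y\mapsto\Phi(py^2,qy^3)$ is continuous and positive on $[0,1]$. By \eqref{eq:rescale} and Proposition~\ref{prop:scaling}, there is $y_0$ independent of $L$ such that $0<Q(y)\leq Cy^{-5/2}\e^{-t_*y}$ on $[y_0,L]$. The case $p=q=0$ gives
\begin{equation}\label{eq:Qstar}
Q_*(y)\sim C_0\Phi(0,0)\,y^{-5/2}\e^{-t_*y}\qquad(y\to\infty).
\end{equation}
In particular, the nonincreasing function $Q_*$ is positive. Since $Q\to Q_*$ uniformly on $[0,y_0]$, we have $Q>0$ on $[0,L]$ for large $L$. Next, \eqref{eq:rescale}, \eqref{eq:tail} and dominated convergence give
$$L^{5/2}\e^{t_*L}\int_L^\infty Q\longrightarrow C_0\Phi(p,q)/t_*>0 .$$
By the identity in \eqref{eq:tail}, it follows that $x\exp(\int_0^LQ)\leq c$. Lemma~\ref{lem:super} now yields $x_\circ\geq x$ and $\E[\e^{t_*X^L}]\leq G(t_*)\exp(\int_0^L\e^{t_*y}Q(y)\dd y)\leq C$.

For the last bound, we may decrease $c$ to $c_*$. Let $\pi(y)=\P(X^L\geq y)$. We then have $x_\circ\geq x_*$, so Lemma~\ref{lem:boltzmann} gives $\pi(y)\geq\overline F_L(x_*;y)/c_*$, which tends to $Q_*(y)/c_*$ as $L\to\infty$.

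Let $1\leq y,y'\leq L$, and split the fluxes entering the root into two independent Poisson processes with half the intensity. The first one has a point in $(y-1,y)$ with probability at least $1-\e^{-c_*\pi(y)/2}\geq(1-\e^{-c_*/2})\pi(y)$, and similarly for the second one and $y'$. Hence
$$\pi(y+y'-2)\geq\varepsilon_0\,\pi(y)\pi(y'),\qquad\text{where}\quad\varepsilon_0=(1-\e^{-c_*/2})^2.$$
Iterating this with a fixed $y'>2$, we obtain
$$\liminf_{L\to\infty}\frac{\log\pi(L)}L\geq\frac{\log(\varepsilon_0Q_*(y')/c_*)}{y'-2}.$$
By \eqref{eq:Qstar}, the right-hand side tends to $-t_*$ as $y'\to\infty$.
\end{proof}

We now show that the fully parked trees with loads at most $L$ become critical no later than $p=\Lambda+o(1)$, and that many of them are then large. Let $x_L\geq x_*$ be the radius of convergence of $M_L$.

\begin{proposition}\label{prop:large}
We have $\limsup_{L\to\infty}L^2\log(x_L/x_*)\leq\beta\Lambda/(6t_*)$. Moreover, if $V=V(L)\geq L^3$, then for large $L$,
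$$\sum_{V\leq k\leq10^4V}M_{L,k}\,x_L^k\geq L^{-3}V^{-1/2}.$$
\end{proposition}
\begin{proof}
\textit{Compactness.} Let $(m,x)\neq(c_*,x_*)$ be real with $x\geq x_*$, and suppose that $Q_{m,x}\geq0$ on $[0,L]$. Let $L'$ be the scale at which its coordinates satisfy $p^3+q^2=1$. If $(m,x)$ lies in a small fixed neighborhood $\mathcal U$ of $(c_*,x_*)$, then $L'$ is large. By \eqref{eq:arc}, \eqref{eq:rescale} and Proposition~\ref{prop:scaling}, we then have $Q_{m,x}(L'y_i)<0$ for some $i$. Thus $L\leq L'\max_iy_i$, and the coordinates of $(m,x)$ at scale $L$ are bounded by a constant.

By \eqref{eq:FQ}, this applies to the continuous curve $x\mapsto(M_L(x),x)$ started at $x=x_*$. For large $L$ the curve starts in $\mathcal U$, because $M_L(x_*)\uparrow c_*$. As long as it is in $\mathcal U$, it is within $O(L^{-2})$ of $(c_*,x_*)$, so it never leaves $\mathcal U$. Therefore $x_L$ and $M_L(x_L)$ are finite, and the coordinates $(p_L,q_L)$ of $(M_L(x_L),x_L)$ are bounded.

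It is enough to prove the proposition along any sequence for which $(p_L,q_L)$ has a limit $(p_\infty,q_\infty)$. By \eqref{eq:FQ}, the function $f=f_{p_\infty,q_\infty}$ is nonnegative on $(0,1]$ and vanishes at $1$. In particular $p_\infty\leq\Lambda$, which is the first claim.

\medskip\noindent\textit{A uniform square-root singularity.} For $p\leq p_L$, let $x$ be given by \eqref{eq:coord}, and let
$$\mathsf q_L(p)=\frac{6t_*L^3}{\beta}\big(M_L(x)-c_*\big)-t_*Lp$$
be the second coordinate of $(M_L(x),x)$. This function is convex and continuous. Since $\overline F_L(x;L)=0$, it satisfies $\Phi_L(p,\mathsf q_L(p))=0$. We must have $\partial_q\Phi_L(p_L,q_L)=0$. Otherwise the implicit function theorem would continue $M_L$ through $x_L$, against Pringsheim's theorem.

It follows that $\Phi=\partial_q\Phi=0$ at $(p_\infty,q_\infty)$, and so $f'(1)=2p_\infty\partial_p\Phi(p_\infty,q_\infty)$. Lemma~\ref{lem:f}(ii) then shows that $\partial_p\Phi(p_\infty,q_\infty)<0$. In a fixed neighborhood of $(p_\infty,q_\infty)$, the zeros of $\Phi_L$ therefore form an analytic graph $p=U_L(q)$ with $U_L'(q_L)=0$. The functions $U_L$ converge with all their derivatives to the corresponding function $U$ for $\Phi$.

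Since $U_L'(q_L)=0$ and $\mathsf q_L$ is convex, the slope $(q_L-\mathsf q_L(p))/(p_L-p)$ tends to $+\infty$ as $p\uparrow p_L$. For each $y\leq L$, the quantity $Q_{M_L(x),x}(y)=\overline F_L(x;y)$ is nondecreasing in $x$. Divide its increment between $p$ and $p_L$ by $q_L-\mathsf q_L(p)$, and let $p\uparrow p_L$. We find that $\partial_qQ_{m,x}(y)\geq0$ at the coordinates $(p_L,q_L)$. Passing to the limit in \eqref{eq:rescale} gives $\partial_qf\geq0$ on $(0,1]$. By Lemma~\ref{lem:f}(iii),
$$U''(q_\infty)=-\frac{\partial_q^2\Phi}{\partial_p\Phi}(p_\infty,q_\infty)<0 .$$
By continuity, on an interval $[p_L-\varepsilon,p_L]$ with $\varepsilon$ independent of $L$, the function $\mathsf q_L$ is the inverse of $U_L$ to the left of $q_L$. Hence
\begin{equation}\label{eq:sqrt}
q_L-\mathsf q_L(p_L-t)\sim\sqrt{2t/|U''(q_\infty)|}\qquad\text{as }L\to\infty\text{ and }t\downarrow0\text{ jointly.}
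\end{equation}

\medskip\noindent\textit{Coefficients.} Consider the second difference
$$\Delta(\theta):=\sum_kM_{L,k}\,x_L^k(1-\e^{-\theta k})^2=M_L(x_L)-2M_L(x_L\e^{-\theta})+M_L(x_L\e^{-2\theta}).$$
The term of \eqref{eq:coord} that is linear in $p$ cancels. Taking $t=6t_*L^2\theta/\beta$ in \eqref{eq:sqrt}, we get $\Delta(\theta)\sim C_1L^{-2}\sqrt\theta$ uniformly for $0<\theta\leq L^{-3}$, with $C_1>0$.

Let $\theta=1/(100V)$. For $k<V$ we have $1-\e^{-\theta k}\leq\frac1{50}(1-\e^{-k/V})$, and for $k>10^4V$ we have $1\leq2(1-\e^{-k/(10^4V)})$. These two ranges thus contribute to $\Delta(\theta)$ at most
$$\frac{\Delta(100\,\theta)}{2500}+4\Delta(\theta/100)=(0.404+o(1))\,\Delta(\theta).$$
The sum in the statement is therefore at least $\Delta(\theta)/2$, which exceeds $L^{-3}V^{-1/2}$ for large $L$.
\end{proof}

\section{Probabilistic consequences}\label{sec:proba}
By \eqref{eq:subcrit} and Lemma~\ref{lem:compare}(ii), with high probability,
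\begin{equation}\label{eq:logsurplus}
\Sigma_n(c_*)\leq\frac{2}{t_*}\log n .
\end{equation}
For $\mu=\delta_1$ we have $\varphi(t)=t-t^2$, so $t_*=1/2$, $c_*=1/4$ and $\beta=2$. In this case \eqref{eq:logsurplus} says that with high probability,
\begin{equation}\label{eq:quarter}
\ell(\bt)\geq|\bt|/4-\log n\qquad\text{for every tree }\bt\subset K_n .
\end{equation}
This only involves the lengths, so we may use it for any $\mu$. If $c<c'$, a $c$-light tree satisfies $(1/c-1/c')\ell(\bt)\leq\Sigma_n(c')$. Thus \eqref{eq:quarter} implies
\begin{equation}\label{eq:size}
N_n(c)\leq\frac{4cc'}{c'-c}\,\Sigma_n(c')+4\log n .
\end{equation}

\subsection{The essential singularity: Theorem \ref{thm:sing}}\label{sec:sing}
\textit{Upper bound.} Fix $0<p_0<p<\Lambda$, and define $L$ by $\eta=\beta p_0/(6L^2)$. Let $c'=c_*+(\beta p/6+o(1))L^{-2}$ be the rate given by Proposition~\ref{prop:meta}. For this rate, $\E[(X^L-L)_+]\leq C\e^{-t_*L}$. By Lemma~\ref{lem:compare}(i) and \eqref{eq:size}, if $\eta$ is small, then with high probability
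$$N_n(c_*+\eta)\leq CL^2\e^{-t_*L}\,n .$$
Since $t_*L=\kappa\sqrt{p_0/\Lambda}/\sqrt\eta$, it suffices to take $p_0$ close to $\Lambda$.

\medskip
For the lower bound we have to connect the trees of Proposition~\ref{prop:packing}. They depend on all the lengths, so we use a property of $K_n$ that does not refer to them.

\begin{lemma}\label{lem:glue}
Let $\rho\in(0,1/4)$. With high probability, $K_n$ contains a path $\mathbf p$ with $\ell(\mathbf p)\leq5\rho n$ such that all but $\rho n/2$ vertices can be joined to $\mathbf p$ by a path of length at most $6\log(1/\rho)$.
\end{lemma}
\begin{proof}
Write $\ell_e=\ell'_e\wedge\ell''_e$, with independent exponential variables of mean $2n$. Start from a uniform vertex, and move $\lfloor\rho n\rfloor$ times along the $\ell'$-shortest edge to an unvisited vertex. The steps are independent exponential variables with means at most $4$, so the resulting path $\mathbf p$ has length at most $5\rho n$ with high probability. Its vertex set is uniform and independent of $\ell''$.

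The number of vertices within $\ell''$-distance $d$ of a given vertex converges in law to the size $\mathcal N$ at time $d$ of a Yule process of rate $1/2$. This variable is geometric with mean $\e^{d/2}$. The balls around two vertices are asymptotically independent, so the proportion of vertices whose ball misses $\mathbf p$ converges in probability to $\E[(1-\rho)^{\mathcal N}]\leq\e^{-d/2}/\rho$. For $d=6\log(1/\rho)$, this is at most $\rho^2<\rho/2$.
\end{proof}

\noindent\textit{Lower bound.} Fix a small $\varepsilon>0$. In what follows, $L$ is large depending on $\varepsilon$, and the constants $C_i$ depend only on $\mu$. Let $(c,x)$ be given by Proposition~\ref{prop:meta} with $p=\Lambda-\varepsilon^2$, and let $V=L^3/\varepsilon$. Propositions~\ref{prop:meta} and~\ref{prop:large} give
$$x_\circ\geq x\geq x_L\exp(-C_2\varepsilon^2L^{-2}).$$
By Lemma~\ref{lem:boltzmann} and Proposition~\ref{prop:large},
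$$\P(\varnothing\text{ is good})=\frac1c\sum_{V\leq k\leq10^4V}M_{L,k}\,x_\circ^k\geq\frac{\exp(-10^4C_2\,\varepsilon L)}{c\,L^3V^{1/2}} .$$
We also have $\P(X^L\geq L)\geq\e^{-(t_*+\varepsilon)L}$. So Proposition~\ref{prop:packing} applies with $\rho=\e^{-(t_*+C_3\varepsilon)L}$. With high probability, there are at least $\rho n$ disjoint $c$-light trees with at least $V$ vertices each.

By Lemma~\ref{lem:glue}, we can join $\lceil\rho n/2\rceil$ of them to $\mathbf p$, each by a path of length at most $6\log(1/\rho)$. Let $\bt$ be a spanning tree of the union of these trees, these paths and $\mathbf p$. As the trees are disjoint and the arrivals are nonnegative,
$$|\bt|\geq\rho nV/2\qquad\text{and}\qquad\ell(\bt)\leq cA(\bt)+C_4L\rho n .$$
By \eqref{eq:quarter}, we have $\ell(\bt)\geq\rho nV/10$ for large $n$. The cost $C_4L\rho n$ of the connections is thus at most $10C_4\varepsilon L^{-2}\ell(\bt)$. Since $c\leq c_*+\beta\Lambda/(6L^2)$, the tree $\bt$ is $(c_*+\eta)$-light for
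$$\eta=(\beta\Lambda/6+C_5\varepsilon)L^{-2}.$$
Every small $\eta$ is of this form for some large $L$. We conclude that with high probability,
$$\frac{N_n(c_*+\eta)}n\geq\rho=\exp\Big(-\frac{(t_*+C_3\varepsilon)\sqrt{\beta\Lambda/6+C_5\varepsilon}}{\sqrt\eta}\Big).$$
The numerator tends to $\kappa$ as $\varepsilon\to0$, and Theorem~\ref{thm:sing} follows.\qed

\subsection{Location of the threshold: Theorem \ref{thm:loc}}
For $c<c_*$, the bounds \eqref{eq:logsurplus} and \eqref{eq:size} give $N_n(c)=O(\log n)$. For $c>c_*$, Theorem~\ref{thm:sing} and monotonicity give $N_n(c)\geq\delta n$.

For $c=c_*$, take $L=(1+\varepsilon)(\log n)/t_*$, and let $c'$ be as in the upper bound of Section~\ref{sec:sing}. Then $n\,\P(X^L>L)\leq Cn^{-\varepsilon}$, so $\Sigma_n(c')\leq L$ with high probability by Lemma~\ref{lem:compare}(ii). Now \eqref{eq:size} gives $N_n(c_*)=O(\log^3n)$. Taking $p$ close to $\Lambda$ and $\varepsilon$ small, we even get that for every $\kappa'\in(0,\kappa)$, with high probability,
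\begin{equation}\label{eq:window}
N_n\big(c_*+(\kappa'/\log n)^2\big)=O(\log^3n).
\end{equation}

We turn to the parking process on $\T$. It is subcritical for $c\leq c_*$ by \eqref{eq:subcrit}. Suppose that it is subcritical for some $c'>c_*$. Then $\E[(X^L-L)_+]\leq\E[(X-L)_+]\to0$ as $L\to\infty$, so $\Sigma_n(c')/n\to0$ in probability by Lemma~\ref{lem:compare}(i). By \eqref{eq:size}, $N_n(c)/n\to0$ for $c\in(c_*,c')$. This contradicts the linear lower bound and completes the proof.\qed

\subsection{Examples}\label{sec:examples}
\textit{Constant arrivals.} We have seen that $t_*=1/2$, $c_*=1/4$ and $\beta=2$, so $\kappa^2=\Lambda/12$. The statement on \eqref{eq:aldous} holds because every solution dominates $c(X-1)$. The formula for the smallest average length is Theorem~\ref{thm:sing} read in the other direction.

The lower bound in \eqref{eq:kmst} is \eqref{eq:quarter}. For the upper bound, fix $\varepsilon>0$ and start from a tree of linear size with average edge length at most $1/4+\varepsilon$. Recall that the edges of a tree with at least $j$ edges can be partitioned into subtrees having between $j$ and $3j$ edges. With $j=k$, we find a tree with between $k$ and $3k$ edges and average edge length at most $1/4+\varepsilon$. Partition this tree again with $j=\lceil\varepsilon k\rceil$. Remove pieces one at a time, keeping the rest connected, until fewer than $k+3j$ edges remain. By \eqref{eq:quarter}, each removed piece has average edge length at least $1/4-o(1)$. The rest therefore has at least $k$ edges and length at most $(k+3j)/4+3\varepsilon k+o(k)$. Pruning leaves gives \eqref{eq:kmst}.

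Let us also look back at the simulations. Table 1 of \cite{A05} lists the density of the optimal tree for seven values $1/4+\eta$ of a Lagrange multiplier, with $0.03\leq\eta\leq0.09$. All seven entries are within $3\%$ of $6.35\,\eta^{5/4}\exp(-0.808/\sqrt\eta)$. The prefactor is only a fit, but it shows that these data are compatible with our theorems.\medskip\\
\textit{Bernoulli arrivals.} Put $\pi_t=\alpha\e^t/(1-\alpha+\alpha\e^t)$. Then $t_*$ is the first positive solution of
$$2t\pi_t+t^2\pi_t(1-\pi_t)=1,\qquad\text{and}\qquad c_*=t_*-t_*^2\pi_{t_*}.$$
In particular, $c_*\sim\log(1/\alpha)$ as $\alpha\to0$.

\subsection{Perspectives}
We have not proved that $N_n(c)/n$ converges for a fixed $c>c_*$, nor that its limit is given by the cavity equations of \cite{A05}. We also expect \eqref{eq:window} to be sharp, in the sense that polynomially large light trees appear as soon as $\kappa'>\kappa$. Proving this would require a version of Proposition~\ref{prop:packing} in which $L$ grows like $\log n$. Finally, the constant $\Lambda$ only depends on the cubic $z^3+pz+q$. It should therefore also govern light trees in sparse random graphs with general capacities, where the threshold is no longer expected to be explicit.

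\end{document}
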